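\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,hyperref}
\usepackage[margin=0.8in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\pd}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\gp}{\nabla_{\|}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defn}[prop]{Definition}
\newtheorem{main}{Theorem}

\title[Traveling waves: the inviscid limit in three dimensions]{The inviscid limit for three-dimensional traveling wave solutions to the free boundary incompressible Navier-Stokes equations}
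\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study a three-dimensional, infinitely deep, viscous and incompressible fluid with gravity and surface tension. A localized pressure moves over its free surface, more slowly than the slowest linear wave. We prove that every nondegenerate inviscid traveling wave without backflow is the vanishing viscosity limit of Navier-Stokes traveling waves driven by the same pressure. No smallness or symmetry is assumed. Degenerate waves, among them unforced solitary waves (lumps), are also limits, after a vanishing finite-dimensional correction of the pressure. It follows that viscous traveling waves exist for all pressures in a ball that does not shrink with the viscosity, that the wave drag obeys the classical dissipation formula, and that one arbitrarily small pressure can sustain both a nearly flat wave and a lump. The proof uses no boundary layer expansion. The available energy estimates are exactly critical, and we close them by showing that a loss of compactness would have to be fed through a single streamline, which carries no energy.
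\end{abstract}
\maketitle

\section{Introduction}

\subsection{Eulerian formulation}
Write $x=(x',x_3)\in\R^2\times\R$ and $\gp=(\pd_1,\pd_2)$. A fluid of unit density and viscosity $\nu>0$ fills the region $\Omega[\eta]=\{x_3<\eta(x')\}$. Its free surface $\Sigma[\eta]$ has normal $\cN[\eta]=(-\gp\eta,1)$ and mean curvature $\mathrm H(\eta)=\gp\cdot(\gp\eta/|\cN[\eta]|)$. Gravity $g>0$ and surface tension $\sigma>0$ are fixed. A pressure $P$ translates over the surface at speed $\gamma>0$, and we look for flows that are steady in its frame:
\begin{equation}\label{NS}
\begin{cases}
v\cdot\nabla v+\nabla\cdot(pI-\nu\D v)=0,\quad \nabla\cdot v=0&\text{in }\Omega[\eta]\\
(pI-\nu\D v)\cN[\eta]=(g\eta-\sigma\mathrm H(\eta)+P)\cN[\eta]&\text{on }\Sigma[\eta]\\
v\cdot\cN[\eta]=0&\text{on }\Sigma[\eta]\\
v\to\gamma e_1,\quad\eta\to0&\text{at infinity.}
\end{cases}
\end{equation}
Here $\D v=\nabla v+\nabla v^{\mathrm t}$, and $p$ is the fluid pressure less its hydrostatic part. By a \emph{strong solution} we mean one with $\eta\in H^{5/2}$, $p\in H^1$, $\nabla v\in H^1$, and $v-\gamma e_1\in L^4$.

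Throughout the paper the speed is below the minimum phase speed of linear waves:
\begin{equation}\label{sub}
0<\gamma<c_{\min}=(4g\sigma)^{1/4}.
\end{equation}
Equivalently, the symbol $\mathfrak m(\xi)=g+\sigma|\xi|^2-\gamma^2\xi_1^2/|\xi|$ satisfies $\mathfrak m(\xi)\gtrsim1+|\xi|^2$.

\subsection{Remarks on previous work}
Traveling waves for the free boundary Navier-Stokes equations were first constructed by Leoni-Tice \cite{LT} for one layer of finite depth, and by Stevenson-Tice \cite{ST} for several layers. More recent work has produced large slow periodic waves (Banihashemi-Nguyen \cite{BN}), bores (Stevenson-Tice \cite{STbore}), and roll waves (Abraham-Wheeler \cite{AW}). These results do not connect viscous waves to the classical inviscid ones. In \cite{LT,ST}, for instance, the forcing must be small in a way that depends on the viscosity. Stevenson-Tice \cite{STsw} established such a connection for small waves in a shallow water model, where a fixed friction term plays an essential part.

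The papers \cite{LT,ST} point to the experiments of Diorio-Cho-Duncan-Akylas \cite{DCDA}, in which an air jet moves over deep water at a speed satisfying \eqref{sub}. Two steady responses are seen there: a shallow depression and, closer to $c_{\min}$, a wave resembling a lump. Cho-Diorio-Akylas-Duncan \cite{CDAD} explained this with a damped model equation. Lumps for the Euler equations on deep water were constructed by Buffoni-Groves-Wahl\'en \cite{BGW}.

For the initial value problem with a free surface, the inviscid limit on short time intervals is due to Masmoudi-Rousset \cite{MR} and Wang-Xin \cite{WX}. Iftimie-Sueur \cite{IS} describe the related boundary layer at a slip wall. Steady inviscid limits have mostly been studied in two dimensions and in fixed domains; see, for example, Guo-Nguyen \cite{GN} and Chen-Wang-Wang \cite{CWW}. We know of no earlier inviscid limit for the three-dimensional system \eqref{NS}, even for small waves.

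\subsection{Inviscid waves}
Given $\eta\in H^3(\R^2)$, let $U[\eta]=\gamma e_1+\nabla\phi$ be the potential flow in $\Omega[\eta]$ that is tangent to $\Sigma[\eta]$ and has $\nabla\phi\in L^2$. Set
\begin{equation}
F(\eta)=g\eta-\sigma\mathrm H(\eta)+\tfrac12(|U[\eta]|^2-\gamma^2)|_{\Sigma[\eta]}.
\end{equation}
An \emph{Euler wave} with pressure $P_0$ is a solution $\eta_0\in H^3$ of $F(\eta_0)+P_0=0$. We always take $P_0$ in the Schwartz class $\mathscr S$. Then $\eta_0$, $U=U[\eta_0]$, and $p_0=(\gamma^2-|U|^2)/2$ solve \eqref{NS} with $\nu=0$. A \emph{lump} is a nonzero Euler wave with $P_0=0$. A profile has \emph{no backflow} if $U\cdot e_1>0$ on the closure of the fluid domain.

The kernel $K$ of $DF(\eta_0)$ has finite dimension $m$ (Proposition \ref{L}). The wave is \emph{nondegenerate} if $m=0$. Lumps are degenerate, since they can be translated. We call $\mathbf P=(P_1,\dots,P_m)\subset C_c^\infty(\R^2)$ \emph{complementary} if $\lambda\cdot\mathbf P$ is $L^2$-orthogonal to $K$ only when $\lambda=0$. Such tuples exist by density.

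\subsection{Statement of main results and discussion}

\begin{main}[Proved in Section \ref{s61}]\label{T1}
Let $\eta_0$ be an Euler wave with pressure $P_0$ and no backflow, and let $\mathbf P$ be complementary. There are $\nu_0,C>0$ such that for each $\nu\in(0,\nu_0)$ there exist $\lambda_\nu\in\R^m$ and a strong solution $(v_\nu,p_\nu,\eta_\nu)$ of \eqref{NS} with pressure $P_\nu=P_0+\lambda_\nu\cdot\mathbf P$ for which the following hold.
\begin{enumerate}
\item If $\eta_0$ is nondegenerate, then $P_\nu=P_0$. In general $\lambda_\nu=o(\nu^{3/4})$.
\item We have $\norm{\eta_\nu-\eta_0}_{C^1_b}\le C\nu^{1/8}$ and, with bulk norms taken in $\Omega[\eta_\nu]\cap\Omega[\eta_0]$,
\[
\norm{\eta_\nu-\eta_0}_{H^{3/2}}+\norm{p_\nu-p_0}_{L^2}+\sup_{t\in\R}\norm{v_\nu-U}_{L^2(t<x_1<t+1)}+\nu^{1/2}\norm{\nabla(v_\nu-U)}_{L^2}\le C\nu^{3/4}.
\]
\item The wave drag satisfies
\[
-\int_{\R^2}P_\nu\,\pd_1\eta_\nu=\frac{2\nu}{\gamma}\int_{\Omega[\eta_0]}|\nabla U|^2+O(\nu^{3/2}).
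\]
\end{enumerate}
\end{main}

The third item justifies, for these waves, the dissipation method of Lamb and Levich \cite{Lamb,Levich}. The theorem applies to waves of arbitrarily large amplitude. Indeed, the absence of backflow is invariant under dilations of the fluid domain, and nondegenerate Euler waves are dense among smooth profiles with no backflow (Proposition \ref{dense}).

For small waves we obtain an existence threshold that does not involve $\nu$.

\begin{main}[Proved in Section \ref{s62}]\label{T2}
There is $\delta_0=\delta_0(g,\sigma,\gamma)>0$ such that the following holds for each $P\in\mathscr S$ with $\norm{P}_{H^2}<\delta_0$. For all $\nu<\nu_0(P)$ the system \eqref{NS} has a strong solution. As $\nu\to0$ these solutions converge, at the rates of Theorem \ref{T1}, to the unique Euler wave with pressure $P$ that is small in $H^4$.
\end{main}

The last result shows that both kinds of response seen in \cite{DCDA} occur in the Navier-Stokes equations, and that they coexist.

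\begin{main}[Proved in Section \ref{s62}]\label{T3}
If $\gamma<c_{\min}$ is sufficiently close to $c_{\min}$, then lumps with no backflow exist. For any lump $\eta_*$ with no backflow the following hold.
\begin{enumerate}
\item The lump is the limit as $\nu\to0$ of strong solutions of \eqref{NS}. Their pressures have a fixed compact support and size $o(\nu^{3/4})$.
\item For each $\iota>0$ there is a nonempty open set $\mathcal P\subset\{P\in H^2:\norm{P}_{H^2}<\iota\}$ with the following property. If $P\in\mathcal P\cap\mathscr S$, then for all $\nu<\nu_0(P)$ the system \eqref{NS} has two distinct strong solutions, one with $\norm{\eta}_{C^1_b}<\iota$ and one with $\norm{\eta-\eta_*}_{C^1_b}<\iota$.
\end{enumerate}
\end{main}

We make no claim about stability. We also do not treat no-slip bottoms or internal interfaces, whose boundary layers are stronger than that of a free surface.

We now describe the proof. The potential flow $U$ solves the bulk equations of \eqref{NS} exactly, but it leaves a tangential stress of size $\nu$ on the surface. This stress creates a rotational correction $w$ in a layer of thickness $\nu^{1/2}$, which is swept into a long wake. The expected sizes are $\nu^{3/4}$ for $w$ in $L^2$ of a cross section, and $\nu^{1/4}$ for $\nabla w$ in $L^2$. At these sizes the Reynolds number of the correction is $\nu^{-1/4}$, so a contraction argument in the energy norm is out of reach. We use degree theory, which only asks for a priori bounds.

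As in \cite{ST}, the linear analysis rests on energy and duality rather than on formulas for viscous symbols. Solenoidal test fields control $w$, while gradient test fields control the pressure and the free surface. The nonlinear estimates, however, are exactly critical. A vortex of diameter $\nu^{1/2}$ and speed one has the same two norms as the boundary layer, and for such a vortex the cubic energy flux is as large as the quadratic one. For a large wave there is no small constant with which to absorb it.

We therefore pass to defect measures as $\nu\to0$. By the concentration-compactness argument of Lions \cite{Lions}, such vortices appear as atoms. Three observations then remove them.
\begin{itemize}
\item The divergence of the limiting energy flux is a measure. Hence the flux has no atoms, and its cubic part cancels the concentrated portion of its quadratic part.
\item A small or distant vortex dissipates more energy than it gains from the strain of $U$. It must therefore be supplied along the streamline through it.
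\item Energy is produced with an integrable density on the surface, so a single streamline receives none.
\end{itemize}
Thus vortices below a fixed strength are absent altogether, and this gap confines the solutions during the homotopy. Concentration that escapes to infinity is not excluded. It is harmless, because every production term in the exact energy identity is localized.

\subsection{Outline of paper}
Section \ref{s2} treats the inviscid problem and Section \ref{s3} the linearized viscous problem. Section \ref{s4} flattens \eqref{NS} and studies it at fixed viscosity. The defect measure argument is in Section \ref{s5}, and the main theorems are proved in Section \ref{s6}. Appendix \ref{app} collects tools from analysis.

\subsection{Conventions of notation}
We write $\jx=(1+|x|^2)^{1/2}$, $\norm{\cdot}$ for the $L^2$ norm, and $|\cdot|_s$ for the norm of $H^s(\R^2)$. Once $\eta_0$ is fixed we set $\Omega=\Omega[\eta_0]$, $\Sigma=\Sigma[\eta_0]$, and $N=\cN[\eta_0]$. Functions on $\Sigma$ are regarded as functions of $x'$, and $\int_\Sigma$ is taken with respect to $dx'$. A field is \emph{tangent} if its normal trace on $\Sigma$ vanishes. We use $(\nabla u)_{ij}=\pd_ju_i$ and $(u\otimes b)_{ij}=u_ib_j$, and divergences of matrices are taken by rows.

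Constants in $\lesssim$ may depend on $g,\sigma,\gamma,\eta_0,\mathbf P$, but not on $\nu$. Any further dependence is shown by a subscript. The viscosity is always small, and $o(1)$ denotes a quantity that tends to zero with $\nu$.

\section{The inviscid problem}\label{s2}

\subsection{Regularity and decay}
After the shear $x\mapsto x+\eta(x')e_3$, the potential solves a Neumann problem in the lower half-space $\R^3_-$ with coefficients polynomial in $\gp\eta$. By standard elliptic theory, for $s\ge3$ the sheared field $U[\eta]-\gamma e_1\in H^{s-1}(\R^3_-)$ is a real analytic function of $\eta\in H^s$, and it is bounded on bounded sets. Thus $F:H^4\to H^2$ is analytic, and the absence of backflow is an open condition. An Euler wave in $H^s$ has $\mathrm H(\eta_0)\in H^{s-3/2}$ and so lies in $H^{s+1/2}$. Hence Euler waves belong to $H^\infty$.

Given $\eta_0\in H^\infty$, fix $\chi_0\in C_c^\infty(\R)$ with $\chi_0=1$ near $0$ and $|\chi_0'|\norm{\eta_0}_{L^\infty}\le1/2$. Write $\bar\eta(x)=\chi_0(x_3)\eta(x')$ for any $\eta$. Then $\Xi=\mathrm{id}+\bar\eta_0e_3$ maps $\R^3_-$ onto $\Omega$, and it turns the Laplace equation into $\nabla\cdot(\mathbf A\nabla\,\cdot)=0$ with $\mathbf A-I\in H^\infty$.

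\begin{prop}[Decay of Euler waves]\label{decay}
If $\eta_0$ is an Euler wave, then $\langle x'\rangle\eta_0\in H^\infty(\R^2)$ and $\jx(U-\gamma e_1)\in H^\infty(\Omega)$.
\end{prop}
\begin{proof}
Let $\mathbb Q$ be the orthogonal projection onto gradients in $L^2(\R^3_-)$, and set $\mathbf G\eta=\gamma(\pd_1\bar\eta\,e_3-\pd_3\bar\eta\,e_1)$. The pair $(\alpha,\eta)=(\nabla(\phi\circ\Xi),\eta_0)$ solves
\begin{equation}\label{flat}
\alpha=\mathbb Q(\mathbf G\eta+f),\qquad g\eta-\sigma\Delta_\|\eta+\gamma\alpha_1|_{x_3=0}=k.
\end{equation}
Here $f=(I-\mathbf A)\alpha$ and $k=-P_0+\beta_1\cdot\alpha|_{x_3=0}+\beta_2:\gp^2\eta$, with coefficients $\beta_i$ that vanish at infinity together with all derivatives.

The field $\mathbf G\eta$ is solenoidal and has normal trace $\gamma\pd_1\eta$. For given $(f,k)$, the system \eqref{flat} therefore reduces to $\mathfrak m(D)\eta=k-\gamma(\mathbb Qf)_1|_{x_3=0}$. By \eqref{sub}, the solution map $(f,k)\mapsto(\alpha,\eta)$ is bounded from $H^j\times H^{j-1}$ to $H^j\times H^{j+1}$ for integers $j\ge1$.

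This map is also bounded when all four spaces carry the weight $\jx$. Indeed, $\langle\xi\rangle^2/\mathfrak m$ is bounded and Lipschitz. After reflection $\mathbb Q$ is a matrix of Riesz transforms, and $\jx^2$ is a Muckenhoupt $A_2$ weight on $\R^3$. Tangential derivatives commute with $\mathbb Q$, and normal derivatives are recovered from the divergence and the curl.

Now split each of $I-\mathbf A$, $\beta_1$, $\beta_2$ into a compactly supported part and a small tail. Regard $P_0$ and the compactly supported terms as data. The resulting linear equation is solved by a Neumann series that converges in both the weighted and the unweighted space. Its unique unweighted solution therefore lies in the weighted space.
\end{proof}

\subsection{The linearized operator}
Let $\eta_0\in H^\infty$ and $U=U[\eta_0]$. For $h\in H^{1/2}$ define $\phi_h\in\dot H^1(\Omega)$ by
\begin{equation}\label{phih}
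\int_\Omega\nabla\phi_h\cdot\nabla\vartheta=-\int_\Sigma h\,U\cdot\nabla\vartheta\quad\text{for all }\vartheta\in C_c^\infty(\overline\Omega).
\end{equation}
Thus $\phi_h$ is harmonic and $N\cdot\nabla\phi_h=\gp\cdot(hU_\||_\Sigma)$, where $U_\|=(U_1,U_2)$. For $s\ge1/2$ we have $\norm{\nabla\phi_h}_{H^{s-1/2}}\lesssim_s|h|_s$. Differentiating the kinematic and Bernoulli conditions gives $DF(\eta_0)=L$, where
\begin{equation}
Lh=\mathcal Bh+(U\cdot\nabla\phi_h)|_\Sigma,\qquad \mathcal Bh=(g-\pd_3p_0)h-\sigma\gp\cdot(\mathbf H\gp h),
\end{equation}
and $\mathbf H$ is the Hessian of $\xi\mapsto\langle\xi\rangle$ at $\gp\eta_0$. By \eqref{phih}, $L$ is symmetric. When $\eta_0=0$ it equals $\mathfrak m(D)$.

\begin{prop}[Fredholm property of $L$]\label{L}
For $s\ge-1$ the map $L:H^{s+2}\to H^s$ is Fredholm of index zero. Its kernel $K\subset H^\infty$ does not depend on $s$, and its range is the annihilator of $K$. In particular, if $\mathbf P$ is complementary, then $(h,\lambda)\mapsto Lh+\lambda\cdot\mathbf P$ is an isomorphism from $(H^{s+2}\cap K^\perp)\times\R^m$ to $H^s$.
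\end{prop}
\begin{proof}
Write $L=E+B$, where $E=g-\sigma\gp\cdot\mathbf H\gp$ is invertible of order two and $B$ has order one. By elliptic regularity and symmetry it suffices to prove that $L:H^1\to H^{-1}$ is Fredholm. Let $E_0$, $B_0$, $\phi^0_h$ be the corresponding objects for the flat surface. Then
\[
E^{-1}L-E_0^{-1}\mathfrak m(D)=E^{-1}(B-B_0)+E^{-1}(E_0-E)E_0^{-1}B_0.
\]
The last term is compact on $H^1$, because $E_0-E:H^2\to H^{-1}$ is compact.

Let $h_n\rightharpoonup0$ in $H^1$. Then $\nabla\phi^0_{h_n}\rightharpoonup0$ in $H^{1/2}$, so $(\mathbf A-I)\nabla\phi_{h_n}^0\to0$ in $L^2$. Also $h_n(U-\gamma e_1)\to0$ in $H^{1/2}(\Sigma)$. By \eqref{phih} we get $\nabla(\phi_{h_n}\circ\Xi-\phi_{h_n}^0)\to0$ in $L^2$. Since $\langle Bh,h\rangle=-\norm{\nabla\phi_h}^2-\int_\Sigma\pd_3p_0h^2$, it follows that $\langle(B-B_0)h_n,h_n\rangle\to0$. So the symmetric operator $B-B_0:H^1\to H^{-1}$ is compact. Therefore $E^{-1}L$ is a compact perturbation of an isomorphism.
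\end{proof}

\begin{prop}[Density of nondegenerate waves]\label{dense}
Let $\eta_*\in H^\infty$ have no backflow, and let $\iota>0$. There is a nonempty open set $\mathcal P\subset\{|P+F(\eta_*)|_2<\iota\}$ such that each $P\in\mathcal P\cap\mathscr S$ admits a nondegenerate Euler wave $\eta_0$ with no backflow and $|\eta_0-\eta_*|_4<\iota$.
\end{prop}
\begin{proof}
The Fredholm operators $DF(t\eta_*):H^4\to H^2$ are analytic in $t$ and invertible at $t=0$. Hence they are invertible for all but finitely many $t\in[0,1]$. Apply the inverse function theorem at $t\eta_*$ for such a $t$ close to $1$.
\end{proof}

\subsection{Extension and weights}\label{s23}
From here through Section \ref{s61}, and in the appendix, we fix $\eta_0$ and $\mathbf P$ as in Theorem \ref{T1}. Then $U_1\ge c_0>0$ on $\overline\Omega$. A higher order reflection of $\phi$ extends $U$ to a gradient field on $\R^3$ with $\jx(U-\gamma e_1)\in H^{12}(\R^3)$. On $\R^3$ set
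\[
p_0=(\gamma^2-|U|^2)/2,\qquad d=\nabla\cdot U,\qquad S_0=\D U-2dI.
\]
Then $U\cdot\nabla U+\nabla p_0=0$ and $\nabla\cdot S_0=0$ everywhere, while $d=0$ in $\Omega$.

By Proposition \ref{decay} and the Sobolev embedding there is a continuous $\rho:\R^3\to(0,\infty)$ with two properties. First, $\rho(x)$ bounds $U-\gamma e_1$, $\bar\eta_0$, and their derivatives up to order eight on the ball $B(x,2+\norm{\eta_0}_{L^\infty})$. Second, $\sum_{j\in\mathbb Z^3}\sup_{B(j,2)}(\jx\rho)^2<\infty$. In particular $\rho\in L^{3/2}\cap L^\infty$, $\jx\rho\in L^2(\Sigma)$, and $\rho\in L^{4/3}(\Sigma)$. The weight $\kappa=\jx\rho+\jx^{-1}$ belongs to $L^4$, vanishes at infinity, and satisfies
\begin{equation}\label{kappa}
\rho\le\min\{\kappa,\kappa^2\},\qquad\sum_{j\in\mathbb Z}\ \sup_{j\le x_1\le j+1}\kappa^2<\infty.
\end{equation}
We fix a continuous $\omega\in L^1(\R)$ with $\kappa(x)^2\le\omega(x_1)$.

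\section{The linearized viscous problem}\label{s3}

\subsection{Function spaces}
Let $\cD=\{Z\in L^6(\Omega;\R^3):\nabla Z\in L^2\}$, with norm $\norm{\nabla Z}$. Let $\cZ=\{Z\in\cD:Z\cdot N\in H^{1/2}\}$, with norm $\norm{\nabla Z}+|Z\cdot N|_{1/2}$. Compactly supported fields are dense in both, and functionals given by integrals are defined first on such fields.

\begin{defn}[Solution and data spaces]
The Hilbert space $X$ consists of all $z=(w,\pi,h,\lambda)$ such that $w\in\cD$ is solenoidal and tangent, $\nabla^2w\in L^2$, $U\cdot\nabla w\in\cD^*$, $\pi\in H^1(\Omega)$, $h\in H^{5/2}\cap K^\perp$, and $\lambda\in\R^m$. An equivalent norm is the sum of
\begin{gather*}
a(z)=\nu^{1/2}\norm{\nabla w}+\norm{\kappa w},\qquad Q(z)=\norm{\pi}+|h|_{3/2}+|\lambda|+\norm{U\cdot\nabla w}_{\cD^*},\\
R(z)=\nu\norm{\nabla^2w}+\norm{\nabla\pi}+|h|_{5/2}.
\end{gather*}
The Hilbert space $Y$ consists of all $(f,k)\in L^2(\Omega;\R^3)\times H^{1/2}(\Sigma;\R^3)$ for which the functional $\langle(f,k),Z\rangle=\int_\Omega f\cdot Z-\int_\Sigma k\cdot Z$ belongs to $\cZ^*$.
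\end{defn}

By Lemma \ref{oseen}, $z\mapsto w$ is bounded from $X$ to $L^4$. Hence $z\mapsto\kappa w\in L^2$ is compact.

\subsection{An estimate without viscosity}
Let $w\in\cD$ be solenoidal and tangent, with $U\cdot\nabla w\in\cD^*$. Then
\begin{equation}\label{grad}
\langle U\cdot\nabla w,Z\rangle=\int_\Omega(w\cdot\nabla U)\cdot Z\quad\text{for all curl-free }Z\in\cD.
\end{equation}
For $Z=\nabla\vartheta$ with $\vartheta\in C_c^\infty(\overline\Omega)$ this follows by integrating by parts twice, and Lemma \ref{helm} gives the general case. By Hardy's inequality, $\norm{w\cdot\nabla U}_{\cD^*}\lesssim\norm{\kappa w}$.

The linearized Euler equations are encoded in the functional
\begin{equation}
\mathcal I_z(Z)=\langle U\cdot\nabla w+w\cdot\nabla U,Z\rangle-\int_\Omega\pi\nabla\cdot Z+\int_\Sigma(Lh+\lambda\cdot\mathbf P)Z\cdot N.
\end{equation}

\begin{lem}[Control of the pressure and the surface]\label{Q}
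For $z\in X$ we have $Q(z)\lesssim\norm{\mathcal I_z}_{\cZ^*}+\norm{\kappa w}$.
\end{lem}
\begin{proof}
Given $f\in L^2(\Omega)$ and $\vartheta\in H^{1/2}$, Lemma \ref{helm} provides a curl-free $Z$ with $\nabla\cdot Z=f$, $Z\cdot N=\vartheta$, and $\norm{Z}_\cZ\lesssim\norm f+|\vartheta|_{1/2}$. By \eqref{grad},
\[
\mathcal I_z(Z)=2\int_\Omega(w\cdot\nabla U)\cdot Z-\int_\Omega\pi f+\int_\Sigma(Lh+\lambda\cdot\mathbf P)\vartheta.
\]
This bounds $\norm\pi$ and $|Lh+\lambda\cdot\mathbf P|_{-1/2}$, and Proposition \ref{L} then bounds $|h|_{3/2}+|\lambda|$. Finally, $U\cdot\nabla w$ is given by \eqref{grad} on curl-free fields and equals $\mathcal I_z-w\cdot\nabla U$ on solenoidal tangent fields. By Lemma \ref{helm} this bounds it in $\cD^*$.
\end{proof}

\subsection{The viscous operator}
For $s\in[0,1]$ define $\Upsilon_s:X\to Y$ by
\[
\Upsilon_sz=\big(U\cdot\nabla w+s\,w\cdot\nabla U+\nabla\cdot(\pi I-\nu\D w),\ (\pi I-\nu\D(w+s\nabla\phi_h))N-(Lh+\lambda\cdot\mathbf P)N\big),
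\]
and put $\Upsilon=\Upsilon_1$. These maps are bounded, since integration by parts gives
\begin{equation}\label{weak}
\langle\Upsilon_sz,Z\rangle=\mathcal I_z(Z)-(1-s)\int_\Omega(w\cdot\nabla U)\cdot Z+\nu\int_\Omega\D(w+s\nabla\phi_h):\nabla Z.
\end{equation}

\begin{prop}[Fredholm property of $\Upsilon$]\label{ups}
For small $\nu$ the operator $\Upsilon$ is Fredholm of index zero, and
\begin{align}
\norm{\nabla w}+Q(z)&\lesssim_\nu\norm{\Upsilon z}_{\cZ^*}+\norm{\kappa w},\label{low}\\
R(z)&\lesssim\norm{\Upsilon z}_{L^2\times H^{1/2}}+\norm{\nabla w}+\norm\pi.\label{high}
\end{align}
\end{prop}
\begin{proof}
\textbf{Step 1: Estimates.} We prove them for every $\Upsilon_s$. Take $Z=w$ in \eqref{weak}. By Lemma \ref{oseen} and Korn's inequality,
\[
\nu\norm{\nabla w}^2\lesssim(\norm{\Upsilon_sz}_{\cZ^*}+\nu|h|_{3/2})\norm{\nabla w}+\norm{\kappa w}^2.
\]
Lemma \ref{Q} gives $Q\lesssim\norm{\Upsilon_sz}_{\cZ^*}+\nu\norm{\nabla w}+\nu|h|_{3/2}+\norm{\kappa w}$. For small $\nu$ these two bounds imply \eqref{low}.

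Lemma \ref{stokes} bounds $\nu\norm{\nabla^2w}+\norm{\nabla\pi}$ by the right side of \eqref{high} plus $\nu|h|_{5/2}$. The normal component of the boundary condition and Proposition \ref{L} give the same bound for $|h|_{5/2}$. This proves \eqref{high}. Thus each $\Upsilon_s$ is semi-Fredholm, and it remains to show that $\Upsilon_0$ is bijective.

\textbf{Step 2: Inverting $\Upsilon_0$.} If $\Upsilon_0z=0$, then testing with $w$ gives $w=0$, and \eqref{low} gives $z=0$. Now let $(f,k)\in Y$ and $\iota>0$. The Lax-Milgram lemma provides a solenoidal tangent $w_\iota\in H^1$ such that
\[
\int_\Omega(\iota w_\iota+U\cdot\nabla w_\iota)\cdot Z+\nu\D w_\iota:\nabla Z=\langle(f,k),Z\rangle
\]
for all solenoidal tangent $Z\in H^1$. Moreover, $\iota\norm{w_\iota}^2+\norm{\nabla w_\iota}^2$ is bounded as $\iota\to0$. By Lemma \ref{helm}, identity \eqref{grad}, and the orthogonality of $w_\iota$ to gradients, $\iota w_\iota+U\cdot\nabla w_\iota$ is bounded in $\cD^*$.

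A weak limit $w\in\cD$ therefore has $U\cdot\nabla w\in\cD^*$ and solves the equation with $\iota=0$ for all solenoidal tangent $Z\in\cD$. The divergence maps the tangent fields of $\cD$ onto $L^2$, so there is an associated pressure $\pi\in L^2$. Lemma \ref{stokes} gives $\nabla^2w,\nabla\pi\in L^2$. Finally, Proposition \ref{L} determines $(h,\lambda)$ so that the normal component of the boundary condition holds.
\end{proof}

\section{Nonlinear analysis at fixed viscosity}\label{s4}

\subsection{Reformulation in the inviscid domain}
We work in the convex open set
\[
\cU_\nu=\{z\in X:|h|_{3/2}<\nu^{2/3},\ \norm{\nabla w}<\nu^{1/6},\ R(z)<\nu^{-1/3}\}.
\]
There $|h|_{17/8}\le\nu^{1/24}$ by interpolation. Extend $h$ to $\Omega$ by $\tilde h(x)=(e^{t\langle D\rangle}h)(x')$, where $t=x_3-\eta_0(x')$. This extension gains half a derivative. Put $\eta=\eta_0+h$ and
\[
\Theta=\mathrm{id}+\tilde he_3,\qquad J=\det\nabla\Theta=1+\pd_3\tilde h,\qquad\mathcal C=J\nabla\Theta^{-\mathrm t}.
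\]
For $z\in\cU_\nu$ the map $\Theta$ is a $C^1$ diffeomorphism from $\Omega$ onto $\Omega[\eta]$, and $\mathcal CN=\cN[\eta]$ on $\Sigma$.

The field $\Lambda h=\nabla\phi_h+\pd_3(\tilde hU)-\nabla\cdot(\tilde hU)e_3$ is solenoidal. It is tangent by \eqref{phih} and the identity $\pd_3U\cdot N=-\gp\cdot(U_\||_\Sigma)$. Define
\[
b=U+\Lambda h+w,\qquad u=J^{-1}\nabla\Theta\,b-U\circ\Theta,\qquad q=\pi-U\cdot\nabla\phi_h.
\]
The physical unknowns associated with $z$ are
\begin{equation}\label{phys}
v=U+u\circ\Theta^{-1},\qquad p=p_0+2\nu d+q\circ\Theta^{-1},\qquad P=P_0+\lambda\cdot\mathbf P.
\end{equation}
As the Piola transform of $b$, the field $v$ is solenoidal and tangent to $\Sigma[\eta]$.

Write $\D_hu=\nabla u\nabla\Theta^{-1}+(\nabla u\nabla\Theta^{-1})^{\mathrm t}$ and
\[
G(h)=gh-\sigma(\mathrm H(\eta)-\mathrm H(\eta_0))-p_0(x',\eta)+p_0(x',\eta_0).
\]
For a homotopy parameter $\tau\in[0,1]$ we set $\Phi_\tau(z)=(\nabla\cdot M+f,\ MN-k)$, where
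\begin{equation}\label{Mfk}
M=u\otimes b+(qI-\nu\D_hu)\mathcal C,\quad f=J(\nabla U\circ\Theta)u,\quad k=\big((G(h)+\lambda\cdot\mathbf P)I+\tau\nu S_0\circ\Theta\big)\cN[\eta].
\end{equation}
By the Piola identity and the identities in Section \ref{s23}, a zero of $\Phi_1$ yields through \eqref{phys} a strong solution of \eqref{NS}. Also $\Phi_0(0)=0$.

\subsection{Estimates of the nonlinear terms}
Put $\bh=(\tilde h,\nabla\tilde h)$ and $y=(b-U,\bh)$. We write $[\cdot,\cdot]$ for any bilinear expression whose coefficients are functions of $(x,\bh)$ with bounded derivatives up to order six. Taylor expansion gives
\begin{equation}\label{r}
u=w+\nabla\phi_h+r,\qquad r=[\bh,y].
\end{equation}
At $\tau=0$ the linear parts of $M$, $f$, and $k$ are, respectively,
\[
(w+\nabla\phi_h)\otimes U+qI-\nu\D(w+\nabla\phi_h),\qquad\nabla U(w+\nabla\phi_h),\qquad(\mathcal Bh+\lambda\cdot\mathbf P)N.
\]
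Since $\nabla U$ is symmetric, they combine to give $\Upsilon z$. Thus $\Phi_\tau(z)=\Upsilon z+(\nabla\cdot M^\sharp+f^\sharp,M^\sharp N-k^\sharp)$, where
\begin{equation}\label{sharp}
\begin{aligned}
M^\sharp&=u\otimes(b-U)+r\otimes U+q(\mathcal C-I)-\nu\D r+\nu[\bh,\nabla u],\\
k^\sharp&=[\bh,\bh]+[\bh,\gp^2h]+[\bh,\lambda\cdot\mathbf P]+\tau\nu(S_0\circ\Theta)\cN[\eta],
\end{aligned}
\end{equation}
and $f^\sharp=[\bh,y]$ has coefficients of size $O(\rho)$. As a functional,
\begin{equation}\label{sharpweak}
\langle\Phi_\tau(z)-\Upsilon z,Z\rangle=-\int_\Omega M^\sharp:\nabla Z+\int_\Omega f^\sharp\cdot Z+\int_\Sigma k^\sharp\cdot Z.
\end{equation}
Its $\cZ^*$ norm is controlled by $\norm{M^\sharp}+\norm{f^\sharp}_{L^{6/5}}+\norm{k^\sharp}_{L^{4/3}}$.

We will use the norm $\norm\psi_*=\norm\psi_{L^\infty}+\norm{\nabla\psi}_{L^3}$. It bounds multiplication by $\psi$ on $L^2$, $H^1$, $\cD$, and $H^{1/2}(\Sigma)$.

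\begin{lem}[Nonlinear estimates]\label{nl}
Let $\beta=\norm{\nabla w}+|h|_{3/2}$. Uniformly for $z\in\cU_\nu$ and $\tau\in[0,1]$ we have
\begin{gather}
\norm r+\norm{u\otimes(b-U)-w\otimes w}\le o(1)Q,\qquad\norm{\nabla r}\le o(1)\beta,\label{n1}\\
\norm{M^\sharp-w\otimes w}+\norm{f^\sharp}_{L^2\cap L^{6/5}}+\norm{k^\sharp}_{L^{4/3}}\lesssim o(1)(Q+\nu\beta)+\tau\nu,\label{n2}\\
\norm{\nabla M^\sharp}+|k^\sharp|_{1/2}\lesssim o(1)(R+Q+1)+\beta^{3/2}\nu^{-1/2}(R+1)^{1/2}.\label{n3}
\end{gather}
\end{lem}
\begin{proof}
We have $\norm\bh_*+|h|_2\lesssim|h|_{17/8}=o(1)$. The fields $\bh$, $\Lambda h$, and $\nabla\phi_h$ are $O(|h|_{3/2})$ in $H^1$ and $O(R)$ in $H^2$. Hence $\norm{\nabla y}\lesssim\beta\lesssim\nu^{1/6}$ and $\nu\norm{\nabla y}_{H^1}\lesssim R+1$. By \eqref{agmon},
\begin{equation}\label{ystar}
\norm y_*\lesssim\mu:=\beta^{1/2}\nu^{-1/2}(R+1)^{1/2},\qquad\nu\mu\lesssim\nu^{5/12}.
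\end{equation}
From \eqref{r} and H\"older's inequality,
\[
\norm r_{L^2\cap L^3}\lesssim\norm\bh_{L^3\cap L^6}\norm y_{L^6}\lesssim|h|_{3/2}\beta,\qquad\norm{\nabla r}\lesssim(\norm\bh_*+\norm\bh_{L^3})\beta.
\]
The same argument bounds $f^\sharp$, since $\rho\in L^3\cap L^\infty$. Next,
\[
u\otimes(b-U)-w\otimes w=(\nabla\phi_h+r)\otimes(b-U)+w\otimes\Lambda h.
\]
Each product has one factor of size $|h|_{3/2}$ in $L^3$ and one of size $\beta$ in $L^6$. This proves \eqref{n1}. Estimate \eqref{n2} now follows from \eqref{sharp}, using $\norm q\lesssim Q$, $\norm\bh_{L^4(\Sigma)}\lesssim|h|_{3/2}$, and $\rho\in L^{4/3}(\Sigma)$.

For \eqref{n3}, the product rule gives
\[
\nu\norm{\nabla^2r}\lesssim\nu\norm\bh_*\norm{\nabla y}_{H^1}+\nu\norm y_*\norm\bh_{H^2}\le o(1)(R+1).
\]
Thus $\nu\norm{\nabla u}_{H^1}\lesssim R+1$. Also $\norm{\nabla u}\lesssim\beta$, so $\norm u_*\lesssim\mu$ and $\norm{\nabla(u\otimes(b-U))}\lesssim\beta\mu$. The $\tau$ term is $O(\nu)$. Every remaining term in \eqref{sharp} carries the small multiplier $\bh$.
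\end{proof}

\begin{prop}[Fredholm property of $\Phi$]\label{fred}
For small $\nu$ the map $(\tau,z)\mapsto\Phi_\tau(z)\in Y$ is $C^2$ on $[0,1]\times\cU_\nu$, and each $D\Phi_\tau(z)$ is Fredholm of index zero. On bounded subsets of $\cU_\nu$, with a constant that may depend on $\nu$ and on the subset,
\begin{equation}\label{D2}
\norm{D^2\Phi_\tau(z)(\dot z,\dot z)}_Y\le C(\norm{\dot y}_*+\norm{\dot y}_{L^4})\norm{\dot z}_X.
\end{equation}
\end{prop}
\begin{proof}
The map $z\mapsto(y,q)$ is linear and bounded into $\{y\in L^4:\nabla y\in H^1\}\times H^1$. The first factor is an algebra that multiplies $H^1$, and products of two of its elements lie in $H^2$. Together with \eqref{sharp} and \eqref{sharpweak} this gives the $C^2$ property. The quantities $q$, $\lambda$, $\gp^2h$, and $\nabla^2y$ enter $\nabla M^\sharp$ and $k^\sharp$ linearly. So in each term of the second derivative one factor $\dot y$ can be estimated in $\norm\cdot_*$, in $L^4(\Omega)$, or in $L^4(\Sigma)$. The last of these norms is controlled by the first two, and \eqref{D2} follows.

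Now fix $z$ and differentiate \eqref{sharp} in a direction $\dot z$. The terms of top order in $\dot z$ have the forms $[\bh,\nabla\dot q]$, $\nu[\bh,\nabla^2\dot y]$, and $\nu[y,\nabla^2\dot\bh]$ in $\nabla\dot M^\sharp$, and $[\bh,\gp^2\dot h]$ in $\dot k^\sharp$. By \eqref{ystar} and $\norm\bh_*=o(1)$, their norms in $L^2$ and $H^{1/2}$, respectively, are at most $o(1)R(\dot z)$.

Every other term is a fixed function times a lower order quantity in $\dot z$. The fixed function can be approximated in the relevant norm by smooth compactly supported ones, so these terms are compact by Rellich's theorem. For the same reason the whole of $(\dot M^\sharp,\dot f^\sharp,\dot k^\sharp)$ is compact with values in $L^2\times(L^2\cap L^{6/5})\times L^{4/3}$.

Suppose that $\dot z_n\rightharpoonup0$ and $D\Phi_\tau(z)\dot z_n\to0$. Then \eqref{low} gives $\norm{\nabla\dot w_n}+Q(\dot z_n)\to0$. The constant in \eqref{high} does not depend on $\nu$, so the top order terms can be absorbed and $R(\dot z_n)\to0$. Hence $D\Phi_\tau(z)$ is semi-Fredholm. Since $\cU_\nu$ is connected, its index is that of $D\Phi_0(0)=\Upsilon$.
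\end{proof}

To show that $\Upsilon$ is injective we will need estimates for approximate zeros as well as exact ones.

\begin{defn}[Admissible pairs]
Let $A\ge1$. A pair $(\tau,z)\in[0,1]\times\cU_\nu$ is \emph{$A$-admissible} if $a(z)\le A\nu^{3/4}$ and $\norm{\Phi_\tau(z)}_Y\le\nu a(z)$. Its \emph{size} is $\ep=a(z)+\tau\nu^{3/4}$.
\end{defn}

\begin{prop}[Bounds for admissible pairs]\label{adm}
For $\nu$ small in terms of $A$, every $A$-admissible pair satisfies
\begin{equation}\label{sizes}
Q(z)+\norm w_{L^4}^2\lesssim_A\ep,\qquad R(z)\lesssim_A\nu^{-1/4},
\end{equation}
and, for all $Z\in\cZ$,
\begin{equation}\label{euler}
\Big|\mathcal I_z(Z)-\int_\Omega w\otimes w:\nabla Z\Big|\le o(1)\,\ep\norm Z_\cZ.
\end{equation}
\end{prop}
\begin{proof}
By \eqref{weak}, \eqref{sharpweak}, and \eqref{n2}, the bound \eqref{euler} holds with $Q+\ep$ in place of $\ep$. Lemma \ref{Q} then gives $Q\lesssim\norm w^2_{L^4}+\ep$. Since $\norm{\nabla w}^3\le\nu^{-3/2}a^3\le A^2\ep$, Lemma \ref{oseen} yields
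\[
\norm w_{L^4}^4\lesssim A^2\ep(\norm w_{L^4}^2+\ep).
\]
This proves the first bound in \eqref{sizes}, and with it \eqref{euler}. Now $\beta\lesssim_A\nu^{1/4}$, so \eqref{high} and \eqref{n3} give $R\lesssim_A\nu^{-1/8}(R+1)^{1/2}$.
\end{proof}

\subsection{The local energy identity}
Define the energy flux $\mathcal F=\frac12|u|^2b+\mathcal C^{\mathrm t}(qI-\nu\D_hu)u$. Consider weights $\zeta\in C^1_b(\overline\Omega)$ whose gradient is supported in a slab $\{t_1\le x_1\le t_2\}$, and put
\[
\mathcal E(\zeta)=\frac\nu2\int_\Omega\zeta J|\D_hu|^2-\int_\Omega\mathcal F\cdot\nabla\zeta.
\]

\begin{prop}[Local energy balance]\label{energy}
For $z\in\cU_\nu$ we have
\begin{equation}\label{id}
\mathcal E(\zeta)=\langle\Phi_\tau(z),\zeta u\rangle-\int_\Omega\zeta(f\cdot u+Jq\,d\circ\Theta)-\tau\nu\int_\Sigma\zeta(S_0\circ\Theta)\cN[\eta]\cdot u+\int_\Sigma B_\zeta.
\end{equation}
Here $B_\zeta$ is a continuous function of $(x',h,\gp h,\lambda)$ that satisfies
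\begin{equation}\label{B}
|B_\zeta|\lesssim(|\nabla\zeta|+\rho|\zeta|)(|h|^2+|\gp h|^2)+\rho|\zeta||\lambda|(|h|+|\gp h|).
\end{equation}
For $A$-admissible pairs it follows that
\begin{equation}\label{ineq}
|\mathcal E(\zeta)|\lesssim\int_\Omega|\zeta|\rho|u|^2+\tau\nu\int_\Sigma|\zeta|\rho|u|+\int_\Sigma|B_\zeta|+o(1)\ep^2.
\end{equation}
The implicit constant does not depend on $A$. The rate in $o(1)$ depends only on $A$, $\norm\zeta_{C^1_b}$, and $t_2-t_1$.
\end{prop}
\begin{proof}
Test $\Phi_\tau(z)$ with $\zeta u$. The field $b$ is solenoidal and tangent, and $\operatorname{tr}(\nabla u\nabla\Theta^{-1})=-d\circ\Theta$. Hence
\[
\langle\Phi_\tau(z),\zeta u\rangle=\mathcal E(\zeta)+\int_\Omega\zeta(f\cdot u+Jq\,d\circ\Theta)+\int_\Sigma\zeta k\cdot u.
\]
To justify this at infinity, replace $\zeta$ by $\chi_T\zeta$ with $\chi_T$ from \eqref{cut}. The extra flux term vanishes as $T\to\infty$, because $|u|^2\in L^2$ and $\mathcal F-\frac\gamma2|u|^2e_1\in L^{4/3}$.

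It remains to rewrite $\int_\Sigma\zeta(G(h)+\lambda\cdot\mathbf P)u\cdot\cN[\eta]$. The kinematic condition reads
\begin{equation}\label{kin}
u\cdot\cN[\eta]=U_\|(x',\eta)\cdot\gp h+\psi(x',h),\qquad\psi(x',h)=-U(x',\eta_0+h)\cdot N.
\end{equation}
Since $\psi(x',0)=0$, we have $|\psi|+|\psi_{x'}|\lesssim\rho|h|$ and $|\psi_h|\lesssim\rho$. In particular the $\lambda$ term obeys \eqref{B}.

Next, $G(h)=\ell_h-\gp\cdot\ell_\xi$ at $\xi=\gp h$, for the Lagrangian
\[
\ell(x',h,\xi)=\tfrac g2h^2-\int_0^h\big(p_0(x',\eta_0+t)-p_0(x',\eta_0)\big)\,dt+\sigma\Big(\langle\gp\eta_0+\xi\rangle-\langle\gp\eta_0\rangle-\frac{\gp\eta_0\cdot\xi}{\langle\gp\eta_0\rangle}\Big).
\]
It satisfies $|\ell|+\rho^{-1}|\ell_{x'}|\lesssim|h|^2+|\xi|^2$ and $|\ell_h|+|\ell_\xi|\lesssim|h|+|\xi|$. The planar field $V=\zeta U_\|(x',\eta)$ has $|\gp V|\lesssim|\nabla\zeta|+\rho|\zeta|$. Integrating by parts twice,
\[
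\int_\Sigma G(h)(V\cdot\gp h+\zeta\psi)=\int_\Sigma-\ell\,\gp\cdot V-V\cdot\ell_{x'}+(\ell_\xi\cdot\gp V)\cdot\gp h+\zeta\psi\ell_h+\ell_\xi\cdot\gp(\zeta\psi).
\]
This proves \eqref{id} and \eqref{B}.

For admissible pairs, \eqref{r}, \eqref{n1}, and Lemma \ref{oseen} give $\norm{\zeta u}_\cZ\lesssim_{A,\zeta}\nu^{-1/2}\ep$. So the first term on the right of \eqref{id} is $O(\nu^{1/2}\ep^2)$. Since $d$ is Lipschitz and vanishes in $\Omega$, we have $\norm{d\circ\Theta}^2\lesssim\int_\Sigma|h|^3\lesssim_A\ep^3$. So the term containing $d$ is $O(\ep^{5/2})$. This proves \eqref{ineq}.
\end{proof}

\begin{prop}[Compactness at fixed viscosity]\label{proper}
Fix a small $\nu$. Suppose that $z_n,z\in\cU_\nu$, $\Phi_{\tau_n}(z_n)=0$, $\tau_n\to\tau$, and $z_n\rightharpoonup z$ in $X$. Then $\Phi_\tau(z)=0$ and $z_n\to z$ in $X$.
\end{prop}
\begin{proof}
Local compactness gives $\Phi_\tau(z)=0$. Apply \eqref{id} with $\zeta=1$ to $z_n$ and to $z$. Every integrand on the right carries a factor bounded by $\rho$, so the right sides converge. Hence $J_n^{1/2}\D_{h_n}u_n\to J^{1/2}\D_hu$ strongly in $L^2$. The coefficients converge boundedly and pointwise, so $\D_{h_n}(u_n-u)\to0$. As $\norm{\bh_n}_{L^\infty}$ is small, Korn's inequality gives $u_n\to u$ in $\cD$.

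Since $u_n-w_n$ is bounded in $L^2$, the sequence $U\cdot\nabla u_n$ is bounded in $\cD^*$. By Lemma \ref{oseen} and \eqref{agmon}, $u_n\to u$ in $L^4$ and in $\norm\cdot_*$.

We claim that $h_n\to h$ uniformly. Otherwise, along a subsequence, there are $|x_n'|\to\infty$ such that $h_n(x_n'+\cdot)\rightharpoonup h_\infty\ne0$ in $H^{5/2}$. Since $u_n\to u$ in $L^4(\Sigma)$, the limit of \eqref{kin} is $\gamma\pd_1h_\infty=0$. This is impossible for a nonzero function in $L^2$.

So $\tilde h_n\to\tilde h$ uniformly, and by interpolation with the $H^3$ bound also in $W^{1,\infty}\cap W^{2,3}$. Since $b=\mathcal C^{\mathrm t}(U\circ\Theta+u)$, we get $\norm{y_n-y}_*+\norm{y_n-y}_{L^4}\to0$. Taylor's formula and \eqref{D2} now give $D\Phi_\tau(z)(z_n-z)\to0$. This operator is Fredholm and $z_n-z\rightharpoonup0$, so $z_n\to z$.
\end{proof}

\section{Estimates in the vanishing viscosity limit}\label{s5}

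The bounds of Proposition \ref{adm} deteriorate with $A$. The next theorem recovers a bound that is independent of $A$, and it also improves its own smallness hypothesis.

\begin{thm}[Uniform bound and absence of concentration]\label{key}
There is $A_0\ge1$ such that for each $A\ge1$ there is $\delta>0$ with the following property. Let $\nu_n\to0$, and let $(\tau_n,z_n)$ be $A$-admissible for $\nu_n$, with size $\ep_n>0$ and
\begin{equation}\label{small}
\norm{\jx^{-1}|w_n|^2}\le\delta\nu_n^{3/4}.
\end{equation}
Then $\liminf\tau_n\nu_n^{3/4}/\ep_n\ge1/A_0$ and $\norm{\jx^{-1}|w_n|^2}+|\lambda_n|=o(\ep_n)$.
\end{thm}
\begin{proof}
We drop the index $n$ and pass to subsequences freely. Assume that $\tau\nu^{3/4}/\ep\to\theta\in[0,1]$ and $\ep^2\nu^{-3/2}\to\alpha\le(A+1)^2$. Set
\[
W=w/\ep,\qquad\Pi=\pi/\ep,\qquad\mathsf M=\ep W\otimes W.
\]
Then $\nu^{1/2}\norm{\nabla W}+\norm{\kappa W}\to1-\theta$. By \eqref{sizes}, $\Pi$ and $\mathsf M$ are bounded in $L^2$, and $(h,\lambda)/\ep$ is bounded in $H^{3/2}\times\R^m$. By \eqref{r} and \eqref{n1},
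\begin{equation}\label{uW}
u/\ep-W-\nabla\phi_{h/\ep}\to0\quad\text{and}\quad\nu^{1/2}\nabla(u/\ep-W)\to0\quad\text{in }L^2.
\end{equation}
For compactly supported $Z\in\cZ$, the bound \eqref{euler} reads
\begin{equation}\label{eq}
\int_\Omega-W\cdot(U\cdot\nabla Z)+(W\cdot\nabla U)\cdot Z-(\Pi I+\mathsf M):\nabla Z+\frac1\ep\int_\Sigma(Lh+\lambda\cdot\mathbf P)Z\cdot N=o(1)\norm Z_\cZ.
\end{equation}
Finally, put $s=\nu^{1/4}\jx^{-1/2}|u|/\ep$ on $\Sigma$. By \eqref{trace}, $s$ is bounded in $L^2(\Sigma)$, so we may assume $s\rightharpoonup s_\infty$. The source term in \eqref{ineq} is
\begin{equation}\label{source}
\ep^{-2}\tau\nu\int_\Sigma|\zeta|\rho|u|=(\theta+o(1))\int_\Sigma|\zeta|\rho\jx^{1/2}s,\qquad\text{where }\rho\jx^{1/2}\in L^2(\Sigma).
\end{equation}

\textbf{Step 1: Bounds on slabs.} Since $U_1\ge c_0$, we have $\mathcal F\cdot e_1\ge\frac{c_0}4|u|^2-C\varpi^2$, where $\varpi=|u||b-U|+|q|+\nu|\nabla u|$. By \eqref{n1} and \eqref{sizes}, $\norm\varpi\lesssim_A\ep$. Let $\zeta=\zeta(x_1)$ decrease from $1$ to $0$. Dropping the dissipation in \eqref{ineq} gives
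\[
\int_\Omega|\zeta'||u|^2\lesssim_A\norm{\zeta'}_{L^\infty}\ep^2+\int_\Omega\zeta\rho|u|^2+\tau\nu\int_\Sigma\zeta\rho|u|+\int_\Sigma|B_\zeta|+o(1)\ep^2.
\]
The right side is $O_A(\ep^2)$, uniformly over the translates of a fixed $\zeta$. With \eqref{uW} and \eqref{kappa} we obtain
\begin{equation}\label{slab}
\sup_t\int_{t<x_1<t+1}|W|^2\lesssim_A1,\qquad\lim_{T\to\infty}\limsup_n\int_{|x|>T}\kappa^2|W|^2=0.
\end{equation}

Now let $\zeta$ decrease on $[-5T,-T]$, with $|\zeta'|\lesssim1/T$ everywhere and $|\zeta'|\gtrsim1/T$ on $[-4T,-2T]$. Each term on the right then has a factor $1/T$, is a tail of an integral weighted by $\rho$, or is $o(1)\ep^2$. By \eqref{B}, \eqref{source}, and \eqref{slab},
\begin{equation}\label{up}
\lim_{T\to\infty}\limsup_n\frac1T\int_{-4T<x_1<-2T}|W|^2=0.
\end{equation}
In other words, no energy enters from upstream.

\textbf{Step 2: The weak limits vanish.} Let $W_\infty$, $\Pi_\infty$, $h_\infty$, $\lambda_\infty$ be local weak limits of $W$, $\Pi$, $h/\ep$, $\lambda/\ep$. Since $\mathsf M\to0$ in $L^1_{\rm loc}$, they solve the linear homogeneous form of \eqref{eq}.

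We apply Kelvin's circulation theorem in weak form. Let $Z_0$ be smooth, solenoidal, and supported in a ball in $\Omega$. Let $Z_t$ be its push-forward under the flow of $U$, so that $\pd_tZ_t=-U\cdot\nabla Z_t+Z_t\cdot\nabla U$. Since $\nabla U$ is symmetric, \eqref{eq} shows that $\int_\Omega W_\infty\cdot Z_t$ is constant.

Along each trajectory $\int|\nabla U|\,dt\lesssim\norm\omega_{L^1}/c_0$, so the flow maps have uniformly bounded gradients. Hence $Z_t$ is bounded in $L^2$ and is supported in a slab of bounded width, which moves continuously to $x_1=-\infty$ as $t\to-\infty$. By \eqref{up} the constant is zero. Thus $W_\infty$ is curl-free, and Lemma \ref{liou} gives $W_\infty=0$.

Equation \eqref{eq} now gives $\Pi_\infty=0$ and $Lh_\infty+\lambda_\infty\cdot\mathbf P=0$. So $h_\infty=0$ and $\lambda_\infty=0$ by Proposition \ref{L}. Consequently
\begin{equation}\label{strong}
\lambda/\ep\to0,\qquad h/\ep\to0\text{ in }H^1_{\rm loc},\qquad\nabla\phi_{h/\ep}\to0\text{ in }L^2_{\rm loc}(\overline\Omega).
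\end{equation}
By \eqref{trace} and \eqref{uW} it also follows that $\norm{s_\infty}\lesssim1$, with a constant independent of $A$.

\textbf{Step 3: Defect measures.} In the sense of Radon measures on $\overline\Omega$, let
\[
|W|^2\rightharpoonup\fe,\qquad\nu|\D W|^2\rightharpoonup\fd,\qquad|\mathsf M|^2\rightharpoonup\fn,\qquad(\mathsf M+2\Pi I)W\rightharpoonup\fj.
\]
For $\zeta\in C_c^\infty(\overline\Omega)$, the Sobolev and Korn inequalities give $\norm{\zeta W}_{L^4}^4\lesssim\norm{\zeta W}\norm{\D(\zeta W)}^3$. Multiplying by $\ep^2$ and passing to the limit, we find for bounded Borel sets $E$ that
\begin{equation}\label{rev}
\fn(E)\lesssim\alpha\,\fe(E)^{1/2}\fd(E)^{3/2}.
\end{equation}
The right side is superlinear in $\fe+\fd$. Subdividing $E$ therefore shows that $\fn$ is purely atomic, as in \cite{Lions}.

The pressure concentrates only where $\mathsf M$ does. To see this, use Lemma \ref{helm} to find a curl-free tangent $Z$ with $\nabla\cdot Z=\zeta\Pi$. Since $\Pi\rightharpoonup0$, we have $Z\rightharpoonup0$ in $\cD$ and $Z\to0$ in $L^2_{\rm loc}$. Test \eqref{eq} with $\zeta Z$. Because $U\cdot\nabla Z=\nabla(U\cdot Z)-(\nabla U)Z$ and $W$ is solenoidal and tangent, the terms linear in $W$ can be written without derivatives of $Z$. So they tend to zero, and we are left with
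\[
\norm{\zeta\Pi}^2\lesssim\norm{\zeta\mathsf M}\norm{\zeta\Pi}+o(1).
\]
Hence $|\fj|(E)\lesssim\fe(E)^{1/2}\fn(E)^{1/2}$. In particular $\fj$ is purely atomic.

By \eqref{n1}, \eqref{uW}, and \eqref{strong}, we have $2\ep^{-2}\mathcal F\rightharpoonup U\fe+\fj$ and $\nu\ep^{-2}J|\D_hu|^2\rightharpoonup\fd$. Let $\mathfrak s=\theta\rho\jx^{1/2}s_\infty\,dx'$. This is a measure on $\Sigma$ of mass $\lesssim\theta$. The limit of \eqref{ineq} is
\begin{equation}\label{lim}
\Big|\int\zeta\,d\fd-\int\nabla\zeta\cdot(U\,d\fe+d\fj)\Big|\le C_0\int|\zeta|\rho\,d\fe+C_0\int|\zeta|\,d\mathfrak s\quad\text{for }\zeta\in C^1_c(\overline\Omega),
\end{equation}
with $C_0$ independent of $A$.

\textbf{Step 4: Atoms lose energy.} Fix $x_0\in\overline\Omega$, and write $\fe_0,\fd_0,\fn_0,\fj_0$ for the masses at $x_0$. In \eqref{lim} take $\zeta=\chi((x-x_0)/t)(x-x_0)\cdot e_i$, where $\chi\in C_c^\infty$ and $\chi(0)=1$. As $t\to0$, $\zeta$ tends to zero uniformly and $\nabla\zeta$ tends boundedly to $e_i1_{\{x_0\}}$. Therefore $U(x_0)\fe_0+\fj_0=0$. Since $\fj$ is purely atomic, we conclude that
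\[
U\fe+\fj=U\fe_c,
\]
where $\fe_c$ is the nonatomic part of $\fe$.

We also obtain $c_0\fe_0\le|\fj_0|\lesssim\fe_0^{1/2}\fn_0^{1/2}$, so $\fe_0\lesssim\fn_0$. Then \eqref{rev} gives $\fn_0\lesssim\alpha^2\fd_0^3$, and hence
\[
\fe_0\lesssim\fn_0^{2/3}\fn_0^{1/3}\lesssim(\alpha\fn_0)^{2/3}\fd_0.
\]
The measure $\alpha\fn$ is the limit of $\nu^{-3/2}|w|^4$. By \eqref{sizes} and \eqref{small}, $\alpha\fn_0\le\min\{C_A,\delta^2\langle x_0\rangle^2\}$. Since $\rho$ vanishes at infinity, we can choose $\delta$, depending only on $A$, so that $C_0\rho(x_0)\fe_0\le\fd_0/2$ for every $x_0$. For $\zeta\ge0$ the inequality \eqref{lim} then becomes
\begin{equation}\label{transport}
\frac12\int\zeta\,d\fd-\int U\cdot\nabla\zeta\,d\fe_c\le C_0\int\zeta\omega(x_1)\,d\fe_c+C_0\int\zeta\,d\mathfrak s.
\end{equation}

\textbf{Step 5: Stream tubes.} The streamline of $U$ through $x\in\overline\Omega$ meets $\{x_1=0\}$ at exactly one point $\mathfrak y(x)$, and $\mathfrak y$ is $C^1$. Let $\chi\in C^1_c(\{x_1=0\})$ be nonnegative. In \eqref{transport} take
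\[
\zeta=\chi(\mathfrak y(x))\exp\Big(-\frac{C_0+1}{c_0}\int_{-\infty}^{x_1}\omega\Big)\zeta_T(x_1),
\]
where $\zeta_T$ rises from $0$ to $1$ inside $(-4T,-2T)$ with slope $O(1/T)$, and falls back to $0$ on $[T,2T]$.

The first factor is constant along streamlines. The derivative of the second absorbs the first term on the right of \eqref{transport}. The falling part of $\zeta_T$ has a favorable sign, and the contribution of the rising part tends to zero by \eqref{up}. Letting $T\to\infty$, we obtain
\begin{equation}\label{tube}
\int\chi\circ\mathfrak y\,(d\fd+\kappa^2d\fe_c)\lesssim\int\chi\circ\mathfrak y\,d\mathfrak s.
\end{equation}

Let $\chi$ decrease to the indicator function of a point. A streamline has zero area in $\Sigma$, so the right side tends to zero. Hence $\fd$ has no atoms. By Steps 3 and 4, $\fn=0$ and $\fe=\fe_c$. Thus $\mathsf M\to0$ in $L^2_{\rm loc}$, and therefore $\norm{\jx^{-1}|w|^2}=o(\ep)$.

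Next let $\chi$ increase to $1$. By \eqref{tube} and \eqref{slab}, $\limsup\norm{\kappa W}^2\lesssim\theta$. Then \eqref{ineq} with $\zeta=1$, together with \eqref{uW}, \eqref{strong}, and Korn's inequality, gives $\limsup\nu\norm{\nabla W}^2\lesssim\theta$. Neither constant depends on $A$. Thus $1-\theta\lesssim\theta^{1/2}$, which forces $\theta\ge1/A_0$ for a constant $A_0$ independent of $A$.
\end{proof}

\section{Proofs of the main results}\label{s6}

\subsection{Existence, convergence, and drag}\label{s61}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $A=A_0+2$, take $\delta$ from Theorem \ref{key}, and define the open set
\[
\mathcal O_\nu=\{z\in\cU_\nu:a(z)<A\nu^{3/4},\ \norm{\jx^{-1}|w|^2}<\delta\nu^{3/4}\}.
\]

\textbf{Step 1: The zero set is compact.} Zeros of $\Phi$ in $[0,1]\times\mathcal O_\nu$ are $A$-admissible. Arguing by contradiction with Theorem \ref{key}, we see that for small $\nu$ all of them satisfy
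\begin{equation}\label{inside}
a(z)\le(A_0+1)\tau\nu^{3/4},\qquad\norm{\jx^{-1}|w|^2}+|\lambda|\le o(1)\nu^{3/4}.
\end{equation}
(If $\ep=0$, then $z=0$ by \eqref{sizes}.) By \eqref{inside} and \eqref{sizes}, the zero set is bounded in $X$ and satisfies each inequality defining $\mathcal O_\nu$ with a fixed margin. Its weak limit points therefore lie in $\mathcal O_\nu$, and Proposition \ref{proper} shows that it is compact.

\textbf{Step 2: Continuation.} By \eqref{inside} and \eqref{sizes}, the only zero of $\Phi_0$ in $\mathcal O_\nu$ is $z=0$. We claim that $\Upsilon=D\Phi_0(0)$ is injective for small $\nu$. Suppose that $\Upsilon z=0$ with $z\ne0$. Then $a(z)>0$ by \eqref{low}, and $\Phi_0(tz)=O(t^2)$. So for small $t>0$ the pair $(0,tz)$ is $A$-admissible, has positive size, and satisfies \eqref{small}. Since $\tau=0$, Theorem \ref{key} rules this out along any sequence $\nu\to0$.

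By Proposition \ref{ups}, $\Upsilon$ is therefore invertible. Proposition \ref{fred} and Lemma \ref{smale} now produce a zero $z\in\mathcal O_\nu$ of $\Phi_1$. Define the solution by \eqref{phys}. The first item of the theorem follows from \eqref{inside}. The second follows from \eqref{r}, \eqref{n1}, \eqref{sizes}, and \eqref{slab}, together with $|h|_{17/8}\le|h|_{3/2}^{3/8}|h|_{5/2}^{5/8}\lesssim\nu^{1/8}$.

\textbf{Step 3: Drag.} Test \eqref{NS} with $\chi_T(v-\gamma e_1)$ and let $T\to\infty$. We have $(v-\gamma e_1)\cdot\cN[\eta]=\gamma\pd_1\eta$, and $g\eta-\sigma\mathrm H(\eta)$ is orthogonal to $\pd_1\eta$. Hence
\[
-\gamma\int_{\R^2}P\pd_1\eta=\frac\nu2\int_{\Omega[\eta]}|\D v|^2=\frac\nu2\int_{\Omega[\eta]}4|\nabla U|^2+4\D U:\nabla(v-U)+|\D(v-U)|^2.
\]
In the first term, replacing $\Omega[\eta]$ by $\Omega$ changes the integral by $O(\nu^{3/4})$. The integral of the last term is $O(\nu^{1/2})$. Since $\nabla\cdot S_0=0$, the trace bound \eqref{trace} gives
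\[
\int_{\Omega[\eta]}\D U:\nabla(v-U)=\int_\Sigma(S_0\circ\Theta)\cN[\eta]\cdot u-2\int_{\Omega[\eta]}d^2=O(\nu^{1/2}).
\]
This proves the third item.
\end{proof}

\subsection{Small waves and lumps}\label{s62}

\begin{proof}[Proof of Theorem \ref{T2}]
By \eqref{sub}, $DF(0)=\mathfrak m(D):H^4\to H^2$ is invertible. For $|P|_2<\delta_0$ the inverse function theorem gives a unique small Euler wave, with $|\eta_0|_4\lesssim|P|_2$. If $\delta_0$ is small, this wave is nondegenerate and has no backflow. Now apply Theorem \ref{T1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Theorem 1.1 of \cite{BGW}, with the bounds stated in Section 1 of that paper, gives the following. For each $\gamma<c_{\min}$ close to $c_{\min}$ there is a nonzero solution $\eta^\gamma\in H^3$ of $F(\eta^\gamma)=0$. As $\gamma\to c_{\min}$ these solutions are bounded in $H^3$ and tend to zero uniformly.

By interpolation $\gp\eta^\gamma\to0$ uniformly. The sheared fields $U[\eta^\gamma]-\gamma e_1$ are bounded in $H^2(\R^3_-)$. If they did not tend to zero uniformly, suitable translates would converge to a nonzero $L^2$ gradient of a harmonic function, either in $\R^3$ or in a half-space with zero Neumann data. No such field exists. Hence $\eta^\gamma$ has no backflow when $\gamma$ is close to $c_{\min}$.

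The first item is Theorem \ref{T1} with $P_0=0$. For the second, apply Proposition \ref{dense} to $\eta_*$ with a tolerance much smaller than $\iota$, $\delta_0$, and $\norm{\eta_*}_{C^1_b}$. Since $F(\eta_*)=0$, each $P\in\mathcal P\cap\mathscr S$ is small. It therefore admits two nondegenerate Euler waves with no backflow, one near $\eta_*$ and one near $0$. Apply Theorem \ref{T1} to each.
\end{proof}

\appendix
\section{Tools from analysis}\label{app}

\subsection{Standard inequalities}
Since $\Omega$ is a Lipschitz subgraph, the usual Sobolev, Hardy, trace, and Korn inequalities hold in scale invariant form. For $f\in\cD$,
\[
\norm f_{L^6}+\norm{\jx^{-1}f}+\norm f_{L^4(\Sigma)}\lesssim\norm{\nabla f}\lesssim\norm{\D f}.
\]
Moreover, the divergence has a bounded right inverse from $L^2$ to the fields of $\cD$ with zero trace. This fact and Korn's inequality follow by scaling from their versions on bounded domains that are star-shaped with respect to a ball; see Chapter III of \cite{Galdi} for the divergence. Agmon's inequality and interpolation give
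\begin{equation}\label{agmon}
\norm f_{L^\infty}+\norm{\nabla f}_{L^3}\lesssim\norm{\nabla f}^{1/2}\norm{\nabla f}_{H^1}^{1/2}.
\end{equation}
Integrating $\pd_3(\jx^{-1}|f|^2)$ and using Hardy's inequality gives
\begin{equation}\label{trace}
\int_\Sigma\jx^{-1}|f|^2\lesssim\norm{\jx^{-1}f}\norm{\nabla f}.
\end{equation}

\subsection{The Helmholtz decomposition}

\begin{lem}[Liouville property]\label{liou}
If $Z$ is curl-free, weakly solenoidal and tangent, and $\jx^{-1}Z\in L^2(\Omega)$, then $Z=0$.
\end{lem}
\begin{proof}
Write $Z=\nabla\psi$ and $\alpha=\nabla(\psi\circ\Xi)$. Then $\mathbf A\alpha$ is solenoidal and tangent in $\R^3_-$, and $(\mathbf A-I)\alpha\in L^2$. The gradient field $\alpha+\mathbb Q((\mathbf A-I)\alpha)$ is solenoidal and tangent, so it reflects to a harmonic field on $\R^3$. Its $L^2$ norm on $B(0,T)$ is $O(T)$, so it vanishes by the mean value property. Thus $\alpha\in L^2$, and then $\int\mathbf A\alpha\cdot\alpha=0$.
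\end{proof}

\begin{lem}[Helmholtz decomposition in $\cD$]\label{helm}
The Leray projection $\mathbb P$ maps $C_c^\infty(\overline\Omega)$ to $H^1$. It extends to a bounded projection of $\cD$ onto the solenoidal tangent fields. Its kernel consists of the curl-free fields, and gradients of functions in $C_c^\infty(\overline\Omega)$ are dense in this kernel. Moreover, there is a bounded linear map $L^2(\Omega)\times H^{1/2}\ni(f,\vartheta)\mapsto Z\in\cZ$ such that $Z$ is curl-free, $\nabla\cdot Z=f$, and $Z\cdot N=\vartheta$.
\end{lem}
\begin{proof}
The first claim is regularity for the Neumann problem. For solenoidal tangent $Z\in H^1$, integration by parts gives
\[
\norm{\nabla Z}^2\le\norm{\nabla\times Z}^2+C\int_\Sigma\rho|Z|^2.
\]
The last term is compact on $\cD$. A contradiction argument and Lemma \ref{liou} therefore give $\norm{\nabla Z}\lesssim\norm{\nabla\times Z}$. So $\mathbb P$ extends to $\cD$, and Lemma \ref{liou} identifies its range and kernel. For $Z\in C_c^\infty(\overline\Omega)$ the potential of $Z-\mathbb PZ$ lies in $\dot H^1\cap\dot H^2$, and cutting it off proves the density claim. For the last claim, construct a field with the given divergence and normal trace by extension and the right inverse of the divergence, and then apply $I-\mathbb P$.
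\end{proof}

\subsection{The Oseen and Stokes operators}
Fix $\chi\in C_c^\infty(\R^3)$ equal to $1$ near $0$. For $T\ge1$ we use the cutoffs
\begin{equation}\label{cut}
\chi_T(x)=\chi(x_1/T^2,x_2/T,x_3/T),\qquad\norm{\pd_1\chi_T}+\norm{\nabla\chi_T}_{L^4}\lesssim1.
\end{equation}
The $L^4$ bound in the next lemma is a version of the embedding that Galdi \cite{Galdi07} used, together with mod 2 degree, for flow past an obstacle.

\begin{lem}[Oseen embedding]\label{oseen}
Let $f\in\cD$, and suppose that $\mathsf m=\norm{U\cdot\nabla f}_{\cD^*}+\norm{\rho f}$ is finite. Then
\[
\sup_t\norm f^2_{L^2(\Omega\cap\{x_1=t\})}\lesssim\mathsf m\norm{\nabla f},\qquad\norm f_{L^4}^4\lesssim\mathsf m\norm{\nabla f}^3,\qquad\langle U\cdot\nabla f,f\rangle=0.
\]
\end{lem}
\begin{proof}
The Piola transform of $U$ under $\Xi$ differs from $\gamma e_1$ by a solenoidal tangent field of size $O(\rho\circ\Xi)$. Hence the even extension $f_0$ of $f\circ\Xi$ satisfies $\norm{\pd_1f_0}_{\dot H^{-1}(\R^3)}\lesssim\mathsf m$. Splitting the integral at $|\xi_1|=|(\xi_2,\xi_3)|$ shows that
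\[
\int_\R\frac{d\xi_1}{s|\xi|^2+s^{-1}\xi_1^2/|\xi|^2}\le2\sqrt2\pi\quad\text{for all }s>0.
\]
By the Cauchy-Schwarz inequality in $\xi_1$ and Plancherel's theorem, $\norm{f_0(t,\cdot)}^2\lesssim s\norm{\nabla f}^2+s^{-1}\mathsf m^2$. Optimizing in $s$ gives the first bound. Ladyzhenskaya's inequality on each plane $\{x_1=t\}$ then gives the second. Finally, $\chi_Tf\to f$ in $\cD$, and $\langle U\cdot\nabla f,\chi_Tf\rangle=-\frac12\int_\Omega|f|^2U\cdot\nabla\chi_T\to0$ by \eqref{cut}.
\end{proof}

\begin{lem}[Stokes regularity with slip]\label{stokes}
Let $w\in\cD$ be solenoidal and tangent, and let $\pi\in L^2$. Suppose that, in the weak sense, $\nabla\cdot(\pi I-\D w)=f\in L^2$ and the tangential part of $(\pi I-\D w)N$ is $k\in H^{1/2}$. Then
\[
\norm{\nabla^2w}+\norm{\nabla\pi}\lesssim\norm f+|k|_{1/2}+\norm{\nabla w}+\norm\pi.
\]
\end{lem}
\begin{proof}
We sum the local $H^2$ estimates of Solonnikov-\v S\v cadilov \cite{SS} over a cover by unit balls $B$. To remove the term $\norm w_{L^2(B)}$, we first subtract a comparison field from $w$ and use the Poincar\'e inequality. On interior balls this field is a constant. On boundary balls it is a combination of the Piola images of $e_1$ and $e_2$ under $\Xi$, which are solenoidal and tangent and have derivatives $O(\rho)$. The total squared error is at most $C\sum_B\sup_B\rho^2\norm w^2_{L^2(B)}\lesssim\norm w_{L^6}^2$.
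\end{proof}

\subsection{Continuation}
We use the mod 2 degree of Smale \cite{Smale} in the following form.

\begin{lem}[Continuation principle]\label{smale}
Let $X,Y$ be separable Banach spaces and let $\mathcal O\subset X$ be open. Let $\Phi:[0,1]\times\mathcal O\to Y$ be $C^2$, with compact zero set and with each $D\Phi_\tau(z)$ Fredholm of index zero. If $\Phi_0$ has exactly one zero, and $D\Phi_0$ is invertible there, then $\Phi_1$ has a zero.
\end{lem}
\begin{proof}
Fredholm maps are locally proper, so $\Phi$ is proper on a closed neighborhood of its zero set. By the Sard-Smale theorem, $\Phi$, $\Phi_0$, and $\Phi_1$ have common regular values arbitrarily close to $0$. The preimage of such a value in this neighborhood is a compact one-dimensional manifold with exactly one endpoint at $\tau=0$. It therefore has an endpoint at $\tau=1$. Now let the regular value tend to $0$.
\end{proof}

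\end{document}
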